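\documentclass[11pt]{amsart}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Mt}{\widetilde M}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\norm}[1]{\|#1\|}

\title[Sharp log-Sobolev inequalities on Coxeter groups]{Sharp log-Sobolev inequalities and hypercontractivity on Coxeter groups}
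\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a Coxeter group with word length $|\cdot|$. On its group von
Neumann algebra we prove the sharp log-Sobolev inequality
$$
  \Ent(|x|^2)\le 2\sum_{g\in W}|g|\,|\wh x(g)|^2 .
$$
Thus the Poisson semigroup of every Coxeter group is hypercontractive with the
optimal time, for all $1<p\le q<\infty$. This follows from an inequality of
Ball--Carlen--Lieb type,
$$
  \Big\|\sum_g x_g\Big\|_q^2\le\sum_g(q-1)^{|g|}\norm{x_g}_q^2,
  \qquad 2\le q<\infty,
$$
which we prove in every tracial von Neumann algebra graded by $W$. The proof is
an induction on length, in which reflections are absorbed by free semicircular
variables.

The sharp log-Sobolev inequality extends to all graph products of Coxeter
groups, cyclic groups of order other than $3$, and surface groups with their
symmetric presentation. On the other hand, it can fail for a conditionally
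negative word length whose Cayley graph has no triangles.
\end{abstract}

\maketitle

\section{Introduction}

A group with a distinguished set of generators carries a natural Laplacian on
the Fourier side. Let $G$ be a nontrivial discrete group with word length
$|\cdot|$ and left regular representation $\lambda$. Let $\mathcal L(G)$ be its
von Neumann algebra, with the trace $\tau(\lambda_g)=\delta_{g,e}$. For
$x=\sum_g\wh x(g)\lambda_g$, the word-length Laplacian, its Dirichlet form and
the Poisson semigroup are
\[
  Lx=\sum_g|g|\,\wh x(g)\lambda_g,\qquad
  \En(x)=\sum_g|g|\,|\wh x(g)|^2,\qquad P_t=e^{-tL}.
\]
By Schoenberg's theorem, the maps $P_t$ are completely positive exactly when
the length is conditionally negative. This holds for all Coxeter
groups~\cite{BJS}.

By a tracial algebra we mean a von Neumann algebra with a faithful normal
tracial state, always denoted by $\tau$. We put
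\[
  \norm{x}_p=\tau(|x|^p)^{1/p},\qquad
  \Ent(y)=\tau(y\log y)-\tau(y)\log\tau(y)\quad(y\ge0).
\]
We study the best constant in the log-Sobolev inequality
\begin{equation}\label{eq:lsi}
  \Ent(|x|^2)\le c\,\En(x).
\end{equation}
Testing on $1+\varepsilon(\lambda_g+\lambda_g^*)$ with $|g|=1$ shows that
$c\ge2$. For a conditionally negative length, the value $c=2$ is equivalent,
by Gross's argument~\cite{Gross}, to hypercontractivity with the Gaussian time
$\frac12\log\frac{q-1}{p-1}$.

The classical cases are $\ZZ_2^n$, due to Bonami~\cite{Bonami} and
Gross~\cite{Gross}, and $\ZZ$, due to Weissler~\cite{Weissler}. Junge,
Palazuelos, Parcet and Perrin~\cite{JPPP} posed the problem for general groups.
They showed that triangles in the Cayley graph, or $3$-loops, are an
obstruction, and left open what happens without them. Among Coxeter groups,
they treated the triangle groups with all labels at least $8$, for $p=2$ and
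even integers $q$, by a computer-assisted argument. For general Coxeter groups
they obtained a non-optimal time depending on the growth rate. Free products
of copies of $\ZZ_2$ were settled in~\cite{JPPPR}, and Ricard and Xu~\cite{RX}
treated free groups for $p=2$ and $q\ge4$.

More recently, Yao~\cite{Yao1} and Xie and Zhang~\cite{XZ1} proved $c=2$ for
$\ZZ_n$, $n\ge4$. The proof in~\cite{XZ1} combines a third-moment estimate with
the cubic majorant of Frank and Ivanisvili~\cite{FI}. Xie and Zhang~\cite{XZ2}
then settled the free groups by a refinement of this method. Yao gave other
proofs for free groups~\cite{Yao2,Yao3} and treated crossed products by cyclic
groups~\cite{Yao3}.

\subsection{Log-Sobolev inequalities on Coxeter groups}

Our main result covers all Coxeter groups, with no condition on the rank or on
the labels.

\begin{theorem}\label{thm:main}
Let $W$ be a nontrivial Coxeter group, with the word length of its Coxeter
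generators. Every $x\in L_2(\mathcal L(W))$ satisfies
\[
  \Ent(|x|^2)\le2\En(x),
\]
and $2$ cannot be replaced by a smaller number.
\end{theorem}

\begin{corollary}[Hypercontractivity]\label{cor:hc}
For such a group, $1<p\le q<\infty$ and $t\ge0$,
\[
  \norm{P_t:L_p(\mathcal L(W))\to L_q(\mathcal L(W))}\le1
  \quad\Longleftrightarrow\quad
  t\ge\frac12\log\frac{q-1}{p-1}.
\]
\end{corollary}

This includes the symmetric groups with the inversion length, the affine Weyl
groups, and all hyperbolic triangle groups.

The third-moment estimates of~\cite{XZ1,XZ2} are not available in this
generality. They grow polynomially with the degree, whereas normalized
homogeneous polynomials on large cubes $\ZZ_2^n$ can have exponentially large
third moments. For the cube itself one can tensorize. A general Coxeter group
may contain large cubes without splitting as a product, so we need an argument
that loses nothing on them.

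\subsection{A convexity inequality for graded algebras}

A \emph{grading} of a tracial algebra $M$ by a group $G$ is a family of
weak$^*$ closed subspaces $(M_g)_{g\in G}$, with weak$^*$ dense span, such that
\begin{equation}\label{eq:grading}
  1\in M_e,\qquad M_gM_h\subset M_{gh},\qquad M_g^*=M_{g^{-1}},\qquad
  \tau(M_g)=0\quad(g\ne e).
\end{equation}
The spaces $M_g$ are orthogonal in $L_2(M)$. A \emph{polynomial} is a finite
sum $x=\sum_gx_g$ with $x_g\in M_g$, and its \emph{support} is
$\{g:x_g\ne0\}$. Group algebras, twisted group algebras and trace-preserving
crossed products are graded. We say that $G$ satisfies \eqref{eq:H} if
\begin{equation}\label{eq:H}
  \norm{x}_q^2\le\sum_g(q-1)^{|g|}\norm{x_g}_q^2
  \tag{$\mathrm H_q$}
\end{equation}
for every polynomial in every tracial algebra graded by $G$.

\begin{theorem}\label{thm:graded}
Every Coxeter group satisfies \eqref{eq:H} for all $2\le q<\infty$.
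Consequently, every polynomial in a tracial algebra graded by a Coxeter group
satisfies
\begin{equation}\label{eq:graded-entropy}
  \Ent(|x|^2)\le\sum_g\Ent(|x_g|^2)+2\sum_g|g|\,\norm{x_g}_2^2.
\end{equation}
\end{theorem}

For $\ZZ_2$ this is the inequality of Ball, Carlen and Lieb~\cite{BCL}. For
$\ZZ_2^n$ it contains the dual form of the matrix-valued inequality
of~\cite{BRW}. The lack of such an inequality for group algebras was pointed
out in the introduction of~\cite{JPPP}. Yao~\cite{Yao3} proved
\eqref{eq:graded-entropy} for positive elements of crossed products by cyclic
groups of order other than $3$.

\begin{remark}
Suppose that a tracial algebra $N$ satisfies $\Ent(|a|^2)\le C\En_N(a)$ for
all $a\in N$, where $\En_N$ is some Dirichlet form. For
$x=\sum_g a_g\lambda_g$ in $N\overline\otimes\mathcal L(W)$, or in any
trace-preserving crossed product $N\rtimes W$, \eqref{eq:graded-entropy} gives
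\[
  \Ent(|x|^2)\le C\sum_g\En_N(a_g)+2\sum_g|g|\,\norm{a_g}_2^2 .
\]
So Theorem~\ref{thm:main} tensorizes with noncommutative factors without loss.
\end{remark}

We outline the proof of Theorem~\ref{thm:graded}. As in~\cite{Yao3}, we
differentiate along the semigroup and write the result in terms of a
derivation $\delta$. We realize $\delta$ with free semicircular variables
$s_r$, indexed by the reflections of $W$:
\[
  \delta x=\sum_g\ \sum_{r:\,|rg|<|g|}s_rx_g .
\]
If $s_r$ is given degree $r$, the enlarged algebra is again graded by $W$, and
$\delta x$ is supported on shorter elements than $x$. This allows an induction
on length, in the spirit of the gradient commutation of Bakry and
\'Emery~\cite{BE}.

The obstacle is that a standard semicircular variable $s$ is not unitary. Put
\[
  c_q=\norm{s}_q>1\qquad(q>2).
\]
Each step of the induction loses a factor $c_q^2$ in the norms of the
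homogeneous components. For $2<q<3$ we prove that the loss is no larger than
this (Proposition~\ref{prop:upper}), and that the same factor is gained when
the derivative is estimated by $\norm{\delta x}_q^2$
(Proposition~\ref{prop:lower}). Both estimates come from a variational formula
for the determinant of an operator-valued semicircular element. The range
$q\ge3$ is easier, but the log-Sobolev inequality needs $q$ close to $2$.

\subsection{Other groups}

Recall that the graph product of groups $G_v$, indexed by the vertices of a
simple graph, is the quotient of their free product in which groups at adjacent
vertices commute. We generate it by the union of the given generating sets.
Cyclic groups carry their usual word length.

\begin{theorem}\label{thm:other}
\leavevmode
\begin{enumerate}
\item The groups $\ZZ$ and $\ZZ_{2m}$, and the surface groups
\[
  \langle b_1,\dots,b_{2k}\mid b_1b_2\cdots b_{2k}=b_{2k}\cdots b_2b_1\rangle,
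  \qquad k\ge2,
\]
satisfy \eqref{eq:H} for $2\le q<\infty$.
\item For odd $n\ge5$, the group $\ZZ_n$ satisfies \eqref{eq:H} for
$2\le q\le3$.
\item For each $q\ge2$, the property \eqref{eq:H} is preserved by graph
products.
\end{enumerate}
Hence Theorem~\ref{thm:main} and Corollary~\ref{cor:hc} hold for every
nontrivial graph product of Coxeter groups, cyclic groups of order other than
$3$, and the surface groups above.
\end{theorem}

This contains the sharp log-Sobolev inequalities for cyclic and free groups
quoted above. Some structural hypothesis is needed, because $3$-loops are not
the only obstruction in the problem of~\cite{JPPP}, even for word lengths.

\begin{proposition}\label{prop:counter}
For every odd $n\ge3$ there is a group with a finite generating set whose
Cayley graph has girth $6$ and embeds isometrically in a Hamming cube, and for
which \eqref{eq:lsi} requires $c>\frac12\log n$.
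\end{proposition}

These word lengths are conditionally negative. By a theorem of
Wirth~\cite{Wirth}, they even satisfy the complete $\Gamma_2$-criterion with the
same optimal constant as Coxeter groups. So Theorem~\ref{thm:main} does not
follow from that curvature bound.

\section{The free reduction}\label{sec:reduction}

From now on $q>2$ and $\theta=q-2$. For $a,b\ge0$ put
\[
  m(a,b)=\int_0^1\bigl((1-u)a+ub\bigr)^\theta\,du ,
\]
so that $(q-1)(a-b)\,m(a,b)=a^{q-1}-b^{q-1}$. Let $Y,A,B$ belong to a tracial
algebra, with $A$ and $B$ self-adjoint. Left multiplication by $A$ and right
multiplication by $B$ commute on $L_2$. Their joint spectral measure
$\mu_Y^{A,B}$ at the vector $Y$ satisfies
\[
  \int f(a)h(b)\,d\mu_Y^{A,B}(a,b)=\tau\bigl(Y^*f(A)Yh(B)\bigr).
\]
For $A,B\ge0$ we define the quadratic form
\[
  Q_{A,B}(Y)=\int m\,d\mu_Y^{A,B}.
\]

Let $\Lambda$ be a group, $\pi$ an orthogonal representation of $\Lambda$ on a
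real Hilbert space $K$, and $\xi:\Lambda\to K$ a cocycle, that is,
$\xi_{gh}=\xi_g+\pi_g\xi_h$. Write $|g|=\norm{\xi_g}^2$. Every conditionally
negative length has this form.

Let $\mathcal S$ be the free Gaussian algebra of $K$~\cite{VDN}. It is the
tracial algebra generated by self-adjoint elements $s(\eta)$, linear in
$\eta\in K$, whose moments satisfy
\begin{equation}\label{eq:wick}
  \tau\bigl(s(\eta_1)\cdots s(\eta_n)\bigr)
  =\sum_{j=2}^n\langle\eta_1,\eta_j\rangle\,
  \tau\bigl(s(\eta_2)\cdots s(\eta_{j-1})\bigr)\,
  \tau\bigl(s(\eta_{j+1})\cdots s(\eta_n)\bigr).
\end{equation}
The group $\Lambda$ acts on $\mathcal S$ through $\pi$, preserving the trace.

Let $M$ be graded by $\Lambda$. The map $x_g\mapsto\lambda_g\otimes x_g$ is a
trace-preserving $*$-homomorphism on polynomials, so it extends to an embedding
of $M$ in $(\mathcal S\rtimes\Lambda)\overline\otimes M$. Let $\Mt$ be the von
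Neumann algebra generated by $\mathcal S\otimes1$ and this copy of $M$. Let
$\EE:\Mt\to M$ be the trace-preserving conditional expectation. Then
\begin{equation}\label{eq:relations}
  x_g\,s(\eta)=s(\pi_g\eta)\,x_g,\qquad
  \EE(ax)=\tau(a)x\qquad(x_g\in M_g,\ a\in\mathcal S,\ x\in M).
\end{equation}
In particular, $M_e$ commutes with $\mathcal S$. For a polynomial $x$, define
\[
  \delta x=\sum_gs(\xi_g)x_g,\qquad Lx=\sum_g|g|\,x_g .
\]
The cocycle identity and \eqref{eq:relations} give
\[
  \delta(xy)=(\delta x)y+x\,\delta y,\qquad
  \delta(x^*)=-(\delta x)^*,\qquad
  \tau\bigl((\delta y)^*\delta x\bigr)=\tau(y^*Lx).
\]
For $x=x^*$ and a real $C^1$ function $\varphi$ we obtain the usual chain rule
(compare~\cite{CS,Yao3})
\begin{equation}\label{eq:chain}
  \tau\bigl(\varphi(x)Lx\bigr)
  =\int\frac{\varphi(a)-\varphi(b)}{a-b}\,d\mu^{x,x}_{\delta x}(a,b).
\end{equation}
Indeed, this is the Leibniz rule when $\varphi$ is a polynomial, and the
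general case follows by $C^1$ approximation.

\begin{proposition}\label{prop:criterion}
Let $\Sigma\subset\Lambda$ be a finite set with at most one element of length
zero. Assume that all polynomials $x\in M$ supported in $\Sigma$ satisfy
\begin{equation}\label{eq:criterion}
  Q_{|x^*|,|x|}(\delta x)
  \le\norm{x}_q^\theta\sum_g|g|\,(q-1)^{|g|-1}\norm{x_g}_q^2 .
\end{equation}
Then they all satisfy \eqref{eq:H}.
\end{proposition}

\begin{proof}
Put $x(t)=\sum_ge^{-t|g|}x_g$. We claim that every polynomial satisfies
\begin{equation}\label{eq:derivative}
  -\frac{d}{dt}\Big|_{t=0}\norm{x(t)}_q^q\le q(q-1)\,Q_{|x^*|,|x|}(\delta x).
\end{equation}
If $x=x^*$, the left side is $q\,\tau(\varphi(x)Lx)$ with
$\varphi(a)=a|a|^\theta$. The divided difference of $\varphi$ equals
$(q-1)m(|a|,|b|)$ when $ab\ge0$. When $ab<0$ it is at most
$\max(|a|,|b|)^\theta\le(q-1)m(|a|,|b|)$. So \eqref{eq:chain} gives the claim.
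For general $x$, apply this to
\[
  X=\begin{pmatrix}0&x\\x^*&0\end{pmatrix},\qquad
  |X|=\begin{pmatrix}|x^*|&0\\0&|x|\end{pmatrix},\qquad
  \delta X=\begin{pmatrix}0&\delta x\\-(\delta x)^*&0\end{pmatrix},
\]
in $\mathbb M_2\otimes M$, graded by the spaces $\mathbb M_2\otimes M_g$. Each
side of \eqref{eq:derivative} has the same value for $X$ as for $x$.

Now let $x\ne0$ be supported in $\Sigma$. Applying \eqref{eq:derivative} and
\eqref{eq:criterion} to $x(t)$, we get
\[
  -\frac{d}{dt}\norm{x(t)}_q^2
  \le\sum_g2|g|\,e^{-2t|g|}(q-1)^{|g|}\norm{x_g}_q^2 .
\]
Integrate over $(0,\infty)$. The limit of $x(t)$ is the single component of
length zero, or $0$ if there is none. This proves \eqref{eq:H}.
\end{proof}

We now specialize to a Coxeter system $(W,S)$. For use in
Section~\ref{sec:other}, we allow a group $F$ of automorphisms of $W$ that
preserve $S$, and put
\[
  \Lambda=W\rtimes F,\qquad |w\sigma|=|w|\quad(w\in W,\ \sigma\in F).
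\]
For Theorem~\ref{thm:graded} one may take $F$ trivial. Let $R$ be the set of
reflections, that is, of conjugates of elements of $S$, and let
$N(g)=\{r\in R:|rg|<|g|\}$. We use the standard identities
\begin{equation}\label{eq:inversions}
  \#N(g)=|g|,\qquad N(gh)=N(g)\,\triangle\,gN(h)g^{-1},
\end{equation}
where $\triangle$ is the symmetric difference. For $W$, see
\cite[Sections~1.3--1.4]{BB}. They extend to $\Lambda$ because
$N(w\sigma)=N(w)$ and $N(\sigma(w))=\sigma(N(w))$.

Let $K=\ell_2(R)$, with basis $(e_r)$, and define
\[
  \xi_g=\sum_{r\in N(g)}e_r,\qquad
  \pi_ge_r=\begin{cases}-e_{grg^{-1}},&grg^{-1}\in N(g),\\
  \phantom{-}e_{grg^{-1}},&\text{otherwise.}\end{cases}
\]
By \eqref{eq:inversions}, $\pi$ is a representation and $\xi$ is a cocycle with
$\norm{\xi_g}^2=|g|$. Writing $s_r=s(e_r)$, we have
\begin{equation}\label{eq:coxeter-relations}
  x_gs_r=\pm s_{grg^{-1}}x_g,\qquad
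  \delta x=\sum_g\sum_{r\in N(g)}s_rx_g .
\end{equation}

\begin{lemma}[Regrading]\label{lem:regrading}
For $\gamma\in\Lambda$, let $\Mt_\gamma$ be the weak$^*$ closed span of the
elements
\[
  s_{r_1}\cdots s_{r_k}x_g,\qquad k\ge0,\quad x_g\in M_g,\quad
  r_1\cdots r_k\,g=\gamma .
\]
Then $(\Mt_\gamma)$ is a grading of $\Mt$ by $\Lambda$.
\end{lemma}

\begin{proof}
The first relation in \eqref{eq:coxeter-relations} respects degrees, since
$gr=(grg^{-1})g$. This gives density and the product rule in
\eqref{eq:grading}. The rule for adjoints follows because $s_r^*=s_r$ and
$r^{-1}=r$. Finally, suppose that
$\tau(s_{r_1}\cdots s_{r_k})\tau(x_g)\ne0$. Then $g=e$. By \eqref{eq:wick},
some noncrossing pairing of $\{1,\dots,k\}$ matches only equal reflections.
Cancelling adjacent pairs one at a time gives $r_1\cdots r_k=e$.
\end{proof}

\section{The semicircular estimates}\label{sec:semicircular}

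Call $Y\in\Mt$ \emph{linear} if it is a finite sum of terms $s(\eta)y$, with
$\eta\in K$ and $y$ a polynomial in $M$. The adjoint of a linear element is
linear. For positive invertible $U\in M$, put
\[
  \Theta(U)=\tau(U-1-\log U).
\]

Self-adjoint linear elements are $M$-valued semicircular in the sense
of~\cite{Shl}, and \eqref{eq:dyson} below is the well-known Dyson equation;
see~\cite{HRS}. The next lemma is a variant of the variational formulas of
Lehner~\cite{Lehner} for the norm, and of Mai and Speicher~\cite{MS} and
Kargin~\cite{Kargin} for the determinant. We prove the form we need, which
holds for any $\Lambda$ and $\pi$.

\begin{lemma}[Determinant formula]\label{lem:determinant}
Let $Y$ be linear and $v>0$. Then
\[
  \tau\log(1+vY^*Y)=\min_{U,V}\bigl\{v\,\tau(UYVY^*)+\Theta(U)+\Theta(V)\bigr\},
\]
where $U,V$ range over the positive invertible elements of $M$. The minimum is
attained at
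\[
  U_v=\EE\bigl((1+vYY^*)^{-1}\bigr),\qquad V_v=\EE\bigl((1+vY^*Y)^{-1}\bigr).
\]
If the maps $a\mapsto\EE(YaY^*)$ and $a\mapsto\EE(Y^*aY)$ preserve $M_e$, then
$U_v,V_v\in M_e$.
\end{lemma}

\begin{proof}
For linear $Y_1,\dots,Y_n$ we have
\[
  \EE(Y_1\cdots Y_n)=\sum_{j=2}^n
  \EE\bigl(Y_1\,\EE(Y_2\cdots Y_{j-1})\,Y_j\bigr)\,\EE(Y_{j+1}\cdots Y_n).
\]
To see this, take $Y_i=s(\eta_i)y_i$ with $y_i$ homogeneous, move the $y_i$ to
the right by \eqref{eq:relations}, and apply \eqref{eq:wick}. Odd moments
vanish, so
\begin{equation}\label{eq:recursion}
  \EE\bigl((YY^*)^n\bigr)=\sum_{j=0}^{n-1}
  \EE\Bigl(Y\,\EE\bigl((Y^*Y)^j\bigr)\,Y^*\Bigr)\,
  \EE\bigl((YY^*)^{n-1-j}\bigr),
\end{equation}
and likewise with $Y$ and $Y^*$ exchanged. Multiplying by $(-v)^n$ and summing
gives
\begin{equation}\label{eq:dyson}
  U_v^{-1}=1+v\,\EE(YV_vY^*),\qquad V_v^{-1}=1+v\,\EE(Y^*U_vY),
\end{equation}
first for small $v$, and then for all $v>0$ by analyticity. The last assertion
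of the lemma also follows from \eqref{eq:recursion} and analyticity.

Let $J_v(U,V)$ be the expression in braces. By \eqref{eq:dyson}, $(U_v,V_v)$ is
a critical point of $J_v$. Any other pair $(U,V)$ is reached at $u=1$ by a path
\[
  U(u)=U_v^{1/2}e^{uA}U_v^{1/2},\qquad V(u)=V_v^{1/2}e^{uB}V_v^{1/2},
\]
with $A,B\in M$ self-adjoint. Along this path $\tau(U(u))$ and $\tau(V(u))$ are
convex in $u$. So is
\[
  \tau\bigl(U(u)YV(u)Y^*\bigr)=\int e^{u(a+b)}\,d\mu_Z^{A,B}(a,b),
  \qquad Z=U_v^{1/2}YV_v^{1/2}.
\]
The functions $\tau\log U(u)$ and $\tau\log V(u)$ have the constant derivatives
$\tau(A)$ and $\tau(B)$. Hence $J_v$ is convex along the path, and the critical
point is a global minimum.

By criticality and \eqref{eq:dyson},
\[
  \frac{d}{dv}J_v(U_v,V_v)=\tau(U_vYV_vY^*)=\frac{\tau(1-U_v)}{v}
  =\frac{d}{dv}\,\tau\log(1+vY^*Y).
\]
Both $J_v(U_v,V_v)$ and $\tau\log(1+vY^*Y)$ tend to $0$ with $v$, so they
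coincide.
\end{proof}

Let $0<\theta<2$. By scaling, there is a constant $0<\kappa<\infty$ such that
\[
  \int_0^\infty\bigl(a^2-\rho^2\log(1+a^2/\rho^2)\bigr)\rho^{\theta-1}\,d\rho
  =\kappa a^q,\qquad a\ge0 .
\]
Lemma~\ref{lem:determinant} with $v=\rho^{-2}$ therefore gives, for linear $Y$,
\begin{equation}\label{eq:variational}
  \kappa\norm{Y}_q^q=\int_0^\infty\max_{U,V}I_\rho(Y;U,V)\,\rho^{\theta-1}\,d\rho,
\end{equation}
where
\[
  I_\rho(Y;U,V)=\tau(YY^*)-\tau(UYVY^*)-\rho^2\bigl(\Theta(U)+\Theta(V)\bigr).
\]
We first use this formula to bound the linear elements that are homogeneous
for the grading of Lemma~\ref{lem:regrading}.

\begin{proposition}[Upper estimate]\label{prop:upper}
Let $2<q<4$ and $\gamma\in\Lambda=W\rtimes F$. If $Y=\sum_{r\in R}s_ry_r$ is a
finite sum with $y_r\in M_{r\gamma}$, then
\[
  \norm{Y}_q^2\le c_q^2\sum_r\norm{y_r}_q^2 .
\]
\end{proposition}

\begin{proof}
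Put $Y_r=s_ry_r$, and discard the zero terms. Let $a\in M_e$ and $r\ne r'$.
Since $a$ commutes with $\mathcal S$, we have $\EE(Y_r^*aY_{r'})=0$. The element
$y_ray_{r'}^*$ has degree $rr'$, and $(rr')r'(rr')^{-1}=rr'r\ne r$. Thus
\[
  \EE(Y_raY_{r'}^*)=\pm\tau(s_rs_{rr'r})\,y_ray_{r'}^*=0 .
\]
The terms with $r=r'$ lie in $M_e$. By Lemma~\ref{lem:determinant}, the maximum
of $I_\rho(Y;U,V)$ is attained at some $U,V\in M_e$. For these $U,V$ the cross
terms vanish. Hence, for weights $p_r>0$ with sum $1$,
\[
  I_\rho(Y;U,V)=\sum_rp_r\,I_\rho\bigl(p_r^{-1/2}Y_r;U,V\bigr).
\]
Bound each term on the right by its own maximum, and integrate. By
\eqref{eq:variational},
\[
  \norm{Y}_q^q\le\sum_rp_r^{1-q/2}\norm{Y_r}_q^q .
\]
Taking $p_r$ proportional to $\norm{Y_r}_q^2$ gives
$\norm{Y}_q^2\le\sum_r\norm{Y_r}_q^2$. Finally, $Y_rY_r^*=s_r^2\,y_ry_r^*$, and
the two factors commute. So $\norm{Y_r}_q=c_q\norm{y_r}_q$ by
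\eqref{eq:relations}.
\end{proof}

The lower estimate needs a comparison of two scalar kernels. Let $s$ be a
standard semicircular variable, and put
\[
  f(a)=\tau\bigl((1+a^2s^2)^{-1}\bigr),\qquad h(a)=\frac1{1+a}.
\]
For $\varphi\in\{f,h\}$ and $0<\theta<1$, define
\[
  k_\varphi(a,b)=\int_0^\infty
  \bigl(1-\varphi(a/\rho)\varphi(b/\rho)\bigr)\rho^{\theta-1}\,d\rho .
\]
These kernels are finite and homogeneous of degree $\theta$.

\begin{lemma}[Kernel comparison]\label{lem:kernel}
If $0<\theta<1$, then $k_f(a,b)\ge k_f(1,1)\,m(a,b)$ for all $a,b\ge0$.
\end{lemma}

\begin{proof}
For $a\ne b$ we have
\[
  1-h(a/\rho)h(b/\rho)=\frac1{a-b}\Bigl(\frac{a^2}{\rho+a}-\frac{b^2}{\rho+b}\Bigr).
\]
Integration gives
\[
  k_h(a,b)=\frac{\pi(1+\theta)}{\sin\pi\theta}\,m(a,b).
\]
So we must show that $k_f/k_f(1,1)\ge k_h/k_h(1,1)$.

For $0<\operatorname{Re}z<1$ consider the Mellin transform
$\wh\varphi(z)=\int_0^\infty(1-\varphi(1/\rho))\rho^{z-1}\,d\rho$. The identity
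$2(1-uv)=(1-u^2)+(1-v^2)+(u-v)^2$ and Plancherel's theorem give
\[
  \frac{k_\varphi(a,b)}{k_\varphi(1,1)}=\frac{a^\theta+b^\theta}{2}
  +\frac1{4\pi}\int_\RR|a^z-b^z|^2\,
  \frac{|\wh\varphi(z)|^2}{k_\varphi(1,1)}\,dy,
  \qquad z=\frac\theta2+iy .
\]
It is therefore enough to prove
\begin{equation}\label{eq:mellin}
  \Big|\frac{\wh f(z)}{\wh h(z)}\Big|^2\ge\frac{k_f(1,1)}{k_h(1,1)},
  \qquad\operatorname{Re}z=\frac\theta2 .
\end{equation}

The absolute moments of the semicircle law are
\[
  C(z)=\tau(|s|^z)=\frac{2^z\,\Gamma(\frac{1+z}2)}{\sqrt\pi\,\Gamma(2+\frac z2)} .
\]
We have $\wh h(z)=\pi/\sin\pi z$ and $\wh f(z)=\pi C(z)/(2\sin\frac{\pi z}2)$.
By the reflection formula,
\[
  \frac{\wh f(z)}{\wh h(z)}=C(z)\cos\frac{\pi z}2
  =\frac{2^z\sqrt\pi}{\Gamma(\frac{1-z}2)\,\Gamma(2+\frac z2)}=:D(z).
\]
The scalar case of \eqref{eq:dyson} reads $a^2f(a)^2=1-f(a)$. Hence
$1-f(1/\rho)^2=\tau\bigl(s^4/(\rho^2+s^2)\bigr)$, and
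$k_f(1,1)=\pi C(\theta+2)/(2\sin\frac{\pi\theta}2)$. Since
$C(\theta+2)=\frac{4(1+\theta)}{4+\theta}C(\theta)$, we obtain
\[
  \frac{k_f(1,1)}{k_h(1,1)}=\frac{4}{4+\theta}\,D(\theta)\le D(\theta).
\]
Now $|\Gamma(u+iy)|\le\Gamma(u)$ for $u>0$, so $|D(z)|\ge D(\theta/2)$. Also
$D(0)=1$, and $D$ is log-concave on $[0,1)$ because $\Gamma$ is log-convex.
Thus $|D(z)|^2\ge D(\theta/2)^2\ge D(\theta)$, which proves \eqref{eq:mellin}.
\end{proof}

\begin{proposition}[Lower estimate]\label{prop:lower}
Let $2<q<3$. If $Y$ is linear and $A,B\in M$ are positive with
$\norm{A}_q=\norm{B}_q$, then
\[
  Q_{A,B}(Y)\le c_q^{-2}\,\norm{A}_q^\theta\,\norm{Y}_q^2 .
\]
\end{proposition}

\begin{proof}
Put
\[
  \alpha=k_f(1,1),\qquad
  \beta=\int_0^\infty\bigl(f(1/\rho)-1-\log f(1/\rho)\bigr)\rho^{\theta+1}\,d\rho .
\]
The integral converges, since the bracket is $O(\rho^{-4})$ at infinity and
$O(|\log\rho|)$ at zero. Choose $U=f(A/\rho)$ and $V=f(B/\rho)$ in
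\eqref{eq:variational}. This gives
\begin{equation}\label{eq:trial}
  \kappa\norm{Y}_q^q\ge\int k_f\,d\mu_Y^{A,B}-\beta\,\tau(A^q+B^q).
\end{equation}

To find the constants, take $M=\CC$, $Y=s$ and $A=B=a>0$. Then
\eqref{eq:trial} reads $\kappa c_q^q\ge\alpha a^\theta-2\beta a^q$. At $a=1$ the
chosen $U,V$ are the optimizers of Lemma~\ref{lem:determinant}, so equality
holds:
\[
  \kappa c_q^q=\alpha-2\beta .
\]

In the general case we may assume, by homogeneity, that $\norm{Y}_q=c_q$ and
$\norm{A}_q=\norm{B}_q=1$. Lemma~\ref{lem:kernel} and \eqref{eq:trial} now give
$\alpha\,Q_{A,B}(Y)\le\kappa c_q^q+2\beta=\alpha$.
\end{proof}

\section{Proofs of the log-Sobolev inequalities}\label{sec:proofs}

The induction proves the following statement, which is slightly more general
than Theorem~\ref{thm:graded}.

\begin{proposition}\label{prop:induction}
Let $G$ be a normal subgroup of $\Lambda=W\rtimes F$ with $G\cap F=\{e\}$, and
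let $2<q<\infty$. In any tracial algebra graded by $\Lambda$, every polynomial
supported in a single coset of $G$ satisfies \eqref{eq:H}.
\end{proposition}

\begin{proof}
We use induction on the largest length $n$ in the support, for all graded
algebras and all cosets at once. A coset of $G$ contains at most one element of
length zero, because $G\cap F=\{e\}$. In particular the case $n=0$ is trivial.

Let $n\ge1$, and let $x\in M$ be supported on elements of length at most $n$ in
a coset $C_0$. By Proposition~\ref{prop:criterion}, it is enough to prove
\eqref{eq:criterion}. Put $A=|x^*|$ and $B=|x|$. We show that
\begin{equation}\label{eq:goal}
  Q_{A,B}(\delta x)\le\norm{x}_q^\theta\sum_g|g|\,(q-1)^{|g|-1}\norm{x_g}_q^2
\end{equation}
by applying the induction hypothesis in $\Mt$, graded as in
Lemma~\ref{lem:regrading}. We will use that
\begin{equation}\label{eq:count}
  \sum_{r\in N(g)}(q-1)^{|rg|}\le|g|\,(q-1)^{|g|-1}.
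\end{equation}

\smallskip
\emph{The case $2<q<3$.} For each coset $C$ of $G$, put
\[
  Y_C=\sum_g\ \sum_{r\in N(g)\cap C}s_rx_g,
  \qquad\text{so that}\qquad \delta x=\sum_CY_C .
\]
If $G=\Lambda$ there is only one term. Let $\mathcal H_C$ be the closed span in
$L_2(\Mt)$ of the spaces $s_rM$, $r\in R\cap C$. These subspaces are mutually
orthogonal and invariant under right multiplication by $M$. They are also
invariant under left multiplication by $A$, because $xx^*$ is supported in $G$
and conjugation by $G$ preserves $C$. Therefore
\[
  Q_{A,B}(\delta x)=\sum_CQ_{A,B}(Y_C).
\]

In $\Mt$ the term $s_rx_g$ has degree $rg$. So $Y_C$ is supported in the coset
$CC_0$, on elements of length at most $n-1$. Its component of degree $\gamma$ is
\[
  Y_{C,\gamma}=\sum_{r\in R\cap C:\ r\in N(r\gamma)}s_rx_{r\gamma}.
\]
Apply Proposition~\ref{prop:lower}, the induction hypothesis, and
Proposition~\ref{prop:upper}, in this order:
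\begin{align*}
  Q_{A,B}(Y_C)
  &\le c_q^{-2}\norm{x}_q^\theta\,\norm{Y_C}_q^2\\
  &\le c_q^{-2}\norm{x}_q^\theta\sum_\gamma(q-1)^{|\gamma|}\norm{Y_{C,\gamma}}_q^2\\
  &\le\norm{x}_q^\theta\sum_g\ \sum_{r\in N(g)\cap C}(q-1)^{|rg|}\norm{x_g}_q^2 .
\end{align*}
Summing over $C$ and using \eqref{eq:count} proves \eqref{eq:goal}.

\smallskip
\emph{The case $q\ge3$.} Now $a\mapsto a^\theta$ is convex, so
$m(a,b)\le\frac12(a^\theta+b^\theta)$. Hence
\begin{equation}\label{eq:one-sided}
  Q_{A,B}(\delta x)\le\tfrac12\,\tau\bigl(|\delta x|^2B^\theta\bigr)
  +\tfrac12\,\tau\bigl(|\delta(x^*)|^2A^\theta\bigr).
\end{equation}
Write $\delta x=\sum_rs_rx^{(r)}$, where $x^{(r)}=\sum_{g:\,r\in N(g)}x_g$. By
\eqref{eq:relations} and H\"older's inequality,
\[
  \tau\bigl(|\delta x|^2B^\theta\bigr)=\sum_r\tau\bigl(|x^{(r)}|^2B^\theta\bigr)
  \le\norm{x}_q^\theta\sum_r\norm{x^{(r)}}_q^2 .
\]
The unitary $\operatorname{sgn}(s_r)$ is a weak$^*$ limit of odd polynomials in
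$s_r$, so it lies in $\Mt_r$. The induction hypothesis applies to
$\operatorname{sgn}(s_r)x^{(r)}$, which is supported in $rC_0$, and gives
\[
  \norm{x^{(r)}}_q^2\le\sum_{g:\,r\in N(g)}(q-1)^{|rg|}\norm{x_g}_q^2 .
\]
By \eqref{eq:count}, the first trace in \eqref{eq:one-sided} is at most the
right side of \eqref{eq:goal}. The same argument applied to $x^*$ bounds the
second trace, since $|g^{-1}|=|g|$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:graded} and~\ref{thm:main}]
Proposition~\ref{prop:induction} with $F=\{e\}$ and $G=W$ gives \eqref{eq:H}
for $q>2$. At $q=2$ it is an equality, and
\[
  \frac{d}{dq}\Big|_{q=2}\norm{x}_q^2=\frac12\Ent(|x|^2).
\]
Comparing the right derivatives of the two sides at $q=2$ gives
\eqref{eq:graded-entropy}.

For $M=\mathcal L(W)$ each $|x_g|$ is a scalar, so $\Ent(|x_g|^2)=0$. This
proves Theorem~\ref{thm:main} for finitely supported $x$. The general case
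follows by truncating the Fourier series, since entropy is lower semicontinuous
on $L_1$. The bound $c\ge2$ was noted after \eqref{eq:lsi}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hc}]
We recall Gross's argument. It applies to any conditionally negative word
length that satisfies \eqref{eq:lsi} with $c=2$. Let $x$ be finitely supported,
positive and invertible. Put $y=P_tx$, $r=1+(p-1)e^{2t}$ and
$\mu=\mu_{\delta y}^{y,y}$. Apply \eqref{eq:lsi} to real polynomials in $y$,
and approximate $a^{r/2}$ in $C^1$. With Cauchy--Schwarz and \eqref{eq:chain},
this gives
\[
  \Ent(y^r)\le2\int\Bigl(\frac{a^{r/2}-b^{r/2}}{a-b}\Bigr)^2d\mu
  \le\frac{r^2}{2(r-1)}\int\frac{a^{r-1}-b^{r-1}}{a-b}\,d\mu
  =\frac{r^2}{2(r-1)}\,\tau(y^{r-1}Ly).
\]
Therefore
\[
  \frac{d}{dt}\log\norm{y}_r
  =\frac1{\tau(y^r)}\Bigl(\frac{2(r-1)}{r^2}\Ent(y^r)-\tau(y^{r-1}Ly)\Bigr)\le0 .
\]
Such elements $x$ are dense in the positive cone of $L_p$. Since $P_t$ is
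completely positive, its $L_p\to L_q$ norm can be computed on that cone
\cite[Lemma~1.1]{JPPP}. This proves sufficiency. Necessity follows by expanding
both norms to second order at $x=1+\varepsilon(\lambda_g+\lambda_g^*)$, with
$|g|=1$.
\end{proof}

\section{Cyclic groups, surface groups and graph products}\label{sec:other}

For the first part we realize the groups as symmetries of a Coxeter Cayley
graph, in the manner of Davis and Januszkiewicz~\cite{DJ}.

\begin{proof}[Proof of Theorem~\ref{thm:other}(1)]
Suppose that $\phi:W\to F$ is a homomorphism with
$\phi(\sigma(w))=\sigma\phi(w)\sigma^{-1}$ for all $\sigma\in F$. Then
$w\sigma\mapsto\phi(w)\sigma$ is a retraction of $\Lambda$ onto $F$. Let $G$ be
its kernel. The group $\Lambda$ acts on the Cayley graph of $W$ by
$(w\sigma)\cdot w'=w\,\sigma(w')$, and $F$ is the stabilizer of $e$. So $G$
acts simply transitively on the vertices. Hence $|\cdot|$ restricts to the word
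length of $G$ for the generators $r\phi(r)$, $r\in S$. A grading by $G$ is also
a grading by $\Lambda$, with zero components outside $G$. By
Proposition~\ref{prop:induction}, $G$ satisfies \eqref{eq:H}.

First let $W$ be dihedral of order $2m$, with $2\le m\le\infty$. Let
$F=\{e,\sigma\}$, where $\sigma$ exchanges the two generators, and let $\phi$
send both generators to $\sigma$. The two generators of $G$ are inverse to each
other, so $G$ is $\ZZ_{2m}$ or $\ZZ$. The group $\ZZ_2$ is itself a Coxeter
group.

Next let
\[
  W=\langle r_i,\ i\in\ZZ_{4k}\mid r_i^2=(r_ir_{i+1})^{2k}=e\rangle,
\]
and let $F$ consist of the permutations $j\mapsto\pm j+l$ of the indices. Define
$\phi(r_i)$ to be the involution $j\mapsto2i+2k-j$. The product
$\phi(r_i)\phi(r_{i+1})$ is the translation by $-2$, which has order $2k$. So
$\phi$ is a homomorphism, and it is equivariant. The generators
$a_i=r_i\phi(r_i)$ satisfy $a_i^{-1}=a_{i+2k}$.

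The Cayley graph of $W$ becomes simply connected when its $4k$-gons with
alternating labels $r_i,r_{i+1}$ are filled in. Reading the polygons at $e$ in
the generators of $G$ gives the remaining defining relations
\[
  a_ia_{i+d}a_{i+2d}\cdots a_{i+(4k-1)d}=e,\qquad d=2k-1 .
\]
Since $d$ is prime to $4k$, these are cyclic permutations of one relation. Put
$b_j=a_{jd}$. Then $b_{j+2k}=b_j^{-1}$, and the relation is
$b_1\cdots b_{2k}b_1^{-1}\cdots b_{2k}^{-1}=e$.
\end{proof}

Odd cycles are not Cayley graphs of Coxeter systems. For them we verify
\eqref{eq:criterion} by interpolation from a fourth-moment bound. This plays
the role of the cubic estimates in~\cite{XZ1,Yao3}.

\begin{proof}[Proof of Theorem~\ref{thm:other}(2)]
The word length of $\ZZ_n$ is conditionally negative~\cite[Appendix~B]{JPPP}.
We use the construction of Section~\ref{sec:reduction} with $\Lambda=\ZZ_n$ and
a cocycle satisfying
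$\langle\xi_k,\xi_l\rangle=\frac12(|k|+|l|-|k-l|)\ge0$. We claim that every
polynomial $y$ satisfies
\begin{equation}\label{eq:fourth}
  \big\|\EE\bigl(|\delta y|^2\bigr)\big\|_2
  \le\sum_k|k|\,\mathrm e^{|k|-1}a_k^2,\qquad a_k=\norm{y_k}_4 .
\end{equation}
We have $\EE(|\delta y|^2)=\sum_{k,l}\langle\xi_k,\xi_l\rangle y_k^*y_l$. By
orthogonality of degrees and H\"older's inequality, the left side of
\eqref{eq:fourth} is at most $\norm{\Phi}_2$. Here $\Phi$ is the function on the
$n$th roots of unity, with the uniform measure, given by
\[
  \Phi(\zeta)=\norm{u_1(\zeta)+u_2(\zeta)}^2,\qquad
  u_1(\zeta)=\sum_{|k|=1}a_k\zeta^k\xi_k,\qquad
  u_2(\zeta)=\sum_{|k|\ge2}a_k\zeta^k\xi_k .
\]
Write
\[
  \sigma=a_1^2+a_{-1}^2,\qquad
  \omega=\sum_{|k|\ge2}|k|\,\mathrm e^{|k|-1}a_k^2,\qquad
  \varepsilon\omega=\sum_{|k|\ge2}|k|\,a_k^2,
\]
where $0\le\varepsilon\le1/\mathrm e<3/8$.

The vectors $\xi_1,\xi_{-1}$ are orthonormal, so $\norm{u_1}^2=\sigma$. For
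$|l|\ge2$, one of the numbers $\langle\xi_{\pm1},\xi_l\rangle$ is $1$ and the
other is $0$ or $\frac12$. Hence
$\Phi_1=2\operatorname{Re}\langle u_1,u_2\rangle$, which has mean zero,
satisfies
\[
  \norm{\Phi_1}_2^2\le4\sigma\cdot\frac54\sum_{|l|\ge2}a_l^2
  \le\frac52\,\varepsilon\sigma\omega .
\]
The function $\Phi_2=\norm{u_2}^2$ has mean $\varepsilon\omega$. By Young's
convolution inequality and H\"older's inequality,
\[
  \norm{\Phi_2}_2^2\le\Bigl(\sum_{|k|\ge2}(|k|a_k^2)^{2/3}\Bigr)^3
  \le\omega^2\sum_{|k|\ge2}\mathrm e^{-2(|k|-1)}
  \le\frac{2\omega^2}{\mathrm e^2-1}\le\frac{\omega^2}3 .
\]
Since $\varepsilon(\frac13-\varepsilon^2)\le\frac2{27}$, we get
\begin{align*}
  \norm{\Phi}_2^2
  &\le(\sigma+\varepsilon\omega)^2
   +\Bigl(\sqrt{\tfrac52\varepsilon\sigma\omega}
   +\omega\sqrt{\tfrac13-\varepsilon^2}\Bigr)^2\\
  &\le\sigma^2+\tfrac{27}{16}\sigma\omega+\tfrac13\omega^2
   +2\sqrt{\tfrac5{27}\sigma\omega^3}\ \le\ (\sigma+\omega)^2 .
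\end{align*}
The last step uses $\frac5{27}\le\frac5{16}\cdot\frac23$. This proves
\eqref{eq:fourth}.

Let $2<q\le3$ and $\norm{x}_q=1$. Let $T$ be the positive operator
\[
  TY=\tfrac12\bigl(|x^*|^{q/2}Y+Y|x|^{q/2}\bigr)
\]
on $L_2(\Mt)$. By Cauchy--Schwarz and \eqref{eq:fourth} for $y$ and $y^*$,
\[
  \norm{T^{1/2}\delta y}_2^2\le\sum_k|k|\,\mathrm e^{|k|-1}\norm{y_k}_4^2,
  \qquad\text{while}\qquad
  \norm{\delta y}_2^2=\sum_k|k|\,\norm{y_k}_2^2 .
\]
Apply Stein interpolation to the family $T^{z/2}\delta$ at the point
$\vartheta=2\theta/q$, for which
$\frac1q=\frac{1-\vartheta}2+\frac\vartheta4$. The usual analytic families are
scalar multiples of $x_k|x_k|^{q(2-z)/4-1}$, so they stay in $M_k$. We obtain
\[
  \norm{T^{\vartheta/2}\delta x}_2^2
  \le\sum_k|k|\,\mathrm e^{\vartheta(|k|-1)}\norm{x_k}_q^2 .
\]
Since $\theta\le1$,
\[
  m(a,b)\le\Bigl(\frac{a+b}2\Bigr)^\theta
  \le\Bigl(\frac{a^{q/2}+b^{q/2}}2\Bigr)^\vartheta .
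\]
Also $\vartheta=2\theta/(2+\theta)\le\log(1+\theta)$. Thus \eqref{eq:criterion}
holds, and Proposition~\ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:other}(3)]
We use induction on the total number of syllables in the reduced words of the
support of $x$, for all graph products of groups satisfying \eqref{eq:H} at
once. If this number is zero, there is nothing to prove. Otherwise choose a
vertex $v$ that occurs in the support. Let $\operatorname{pr}:G\to G_v$ be the
canonical retraction, and let $G'$ be its kernel.

It is well known, and is seen by comparing presentations of $G=G'\rtimes G_v$,
that $G'$ is again a graph product. Its vertex groups are the $G_w$ with $w$
adjacent to $v$, and the conjugates $hG_wh^{-1}$, $h\in G_v$, for the other
vertices $w\ne v$. Its graph consists of copies of the original graph with $v$
removed, glued along the neighbors of $v$. Let $|\cdot|'$ be its word length.

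If $\operatorname{pr}(g)=h$, a word for $gh^{-1}\in G'$ is obtained from a
reduced word for $g$ by deleting the syllables in $G_v$ and conjugating the
others. Hence
\begin{equation}\label{eq:lengths}
  |h|+|gh^{-1}|'\le|g| .
\end{equation}
The number of syllables does not increase, and it decreases if $g$ has a
syllable in $G_v$.

Put $y_h=\sum_{\operatorname{pr}(g)=h}x_g$. The map $\operatorname{pr}$ induces a
grading of $M$ by $G_v$, so
\[
  \norm{x}_q^2\le\sum_{h\in G_v}(q-1)^{|h|}\norm{y_h}_q^2 .
\]
Fix $h$. Grade $\mathbb M_2\otimes M$ by giving $e_{ij}\otimes M_g$ the degree
$d_igd_j^{-1}$, where $d_1=e$ and $d_2=h$. Then $e_{12}\otimes y_h$ lies in the
subalgebra graded by $G'$, and its support has fewer syllables in total than
that of $x$. By induction,
\[
  \norm{y_h}_q^2\le\sum_{\operatorname{pr}(g)=h}(q-1)^{|gh^{-1}|'}\norm{x_g}_q^2 .
\]
Together with \eqref{eq:lengths}, this gives \eqref{eq:H}.

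For the last assertion of the theorem, we now have \eqref{eq:H} for
$2\le q\le3$. This gives the log-Sobolev inequality as in
Section~\ref{sec:proofs}. Graph products of normalized positive definite
functions are positive definite~\cite{Atkinson}. Applied to $e^{-t|\cdot|}$,
this shows that the word length is conditionally negative. So the proof of
Corollary~\ref{cor:hc} applies as well.
\end{proof}

\section{A counterexample without $3$-loops}

\begin{proof}[Proof of Proposition~\ref{prop:counter}]
Write $n=2k+1$. Let $G$ be the free product of a cyclic group
$\langle h\rangle$ of order $n$ and a free group on $u_1,\dots,u_k$. Take as
generators the elements $u_j$ and $h^{-j}u_j$, $1\le j\le k$, and their
inverses.

The vertex $h^iu_j$ of the Cayley graph is adjacent to $h^i$ and to $h^{i+j}$.
Let $X$ be the subgraph formed by these edges. It is the complete graph on
$\langle h\rangle$ with every edge subdivided once. It has girth $6$, and
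\[
  h^i\mapsto\{i\},\qquad h^iu_j\mapsto\{i,i+j\}
\]
embeds it isometrically in the Hamming cube of subsets of $\ZZ_n$.

The translates $gX$, $g\in G/\langle h\rangle$, partition the edges of the
Cayley graph. The incidence graph between these translates and the elements of
$G$ is a tree. Indeed, it is the Bass--Serre tree~\cite{Serre} of the graph of
groups with vertex groups $\langle h\rangle$ and $\{e\}$, joined by $k+1$ edges.
So every cycle lies in one translate of $X$, and distances are sums of distances
within translates. Thus the Cayley graph has girth $6$ and embeds isometrically
in a Hamming cube, with one set of coordinates for each translate.

We have $|h^i|=2$ whenever $h^i\ne e$. Let
$x=n^{-1/2}\sum_{i\in\ZZ_n}\lambda_{h^i}$. Then $x^2$ is $n$ times a projection
of trace $1/n$. Therefore
\[
  \Ent(x^2)=\log n,\qquad \En(x)=2\Bigl(1-\frac1n\Bigr)<2 .\qedhere
\]
\end{proof}

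\begin{remark}
For $n\ge55$ the constant exceeds $2$, so Corollary~\ref{cor:hc} fails for these
groups. The obstruction is a large finite subgroup of small diameter. We have no
characterization of the conditionally negative word lengths with $c=2$. In
particular, the argument above does not cover all groups acting simply
transitively on the vertices of a CAT(0) cube complex.
\end{remark}

\end{document}
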